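\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\bR{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Regularity for the Navier-Stokes equations under one-sided Serrin
conditions on the head pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Cauchy problem for the incompressible Navier-Stokes equations
when only an upper bound of the head pressure $\theta=|u|^2/2+p$ is given.
In $\bR^3$, certain bounds that are uniform in time were known to imply
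regularity. We prove that $\theta_+\in L^q_tL^s_x$ suffices on the whole scale
invariant line $2/q+3/s=2$, both endpoints included. The analogue holds in
every dimension $n\ge3$ for $s>n/2$. In $\bR^3$ we also show that
$p_-\in L^q_tL^s_x$ suffices when $2/q+3/s<2$.
\end{abstract}

\section{Introduction and main results}

A viscous incompressible fluid filling $\bR^n$, $n\ge3$, with unit viscosity
and no external force, evolves according to
\begin{equation}\label{NS}
\left\{
\begin{aligned}
\partial_tu-\Delta u+(u\cdot\nabla)u+\nabla p&=0\\
\dv u&=0
\end{aligned}
\right.
\qquad\text{in }\bR^n\times[0,T).
\end{equation}
Throughout, $T$ is finite and the pressure is normalized by
$p=(-\Delta)^{-1}\partial_i\partial_j(u_iu_j)$. We call $u$ a regular solution
if $u\in C^1([0,T);H^m(\bR^n))$ for every $m$. A regular solution which is
bounded on $\bR^n\times[0,T)$ continues as a regular solution beyond $T$.
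We write $h_\pm=\max\{\pm h,0\}$, and
$$\theta:=\frac{|u|^2}{2}+p$$
is the total head pressure, also called the Bernoulli pressure.

By the Ladyzhenskaya-Prodi-Serrin criterion (see \cite{T}), no singularity
forms if $u\in L^{2q}(0,T;L^{2s}(\bR^n))$, where $s>n/2$ and
\begin{equation}\label{line}
\frac2q+\frac ns=2.
\end{equation}
Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS} obtained the endpoint $n=3$,
$s=3/2$. Criteria on the pressure go back to, among others, Chae and Lee
\cite{CL}, and Berselli and Galdi \cite{BG} showed that
$p\in L^q(0,T;L^s(\bR^n))$ is sufficient under \eqref{line} with $s>n/2$.
All these hypotheses bound a quantity in absolute value.

For the stationary equations, a bound from one side is enough. Frehse and
R\r{u}\v{z}i\v{c}ka \cite{FR0,FR1,FR4} and Struwe \cite{S} discovered that an
upper bound of $\theta$ controls weighted integrals of $|u|^2$ and $|p|$.
In the form given by Li and Yang \cite[Proposition 2.3]{LY}, a bound of
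$\theta_+$ in $L^s$, $s>n/2$, together with the energy bounds, yields interior
$C^1$ estimates. They used it to construct regular stationary solutions on
$\bR^n$ for $n\le15$. Wang and Yang \cite{WY} have since removed the restriction
on $n$; see also \cite{GLWX}.

Less is known about one-sided conditions for \eqref{NS}. Seregin and
\v{S}ver\'ak \cite{SS} proved regularity in $\bR^3$ when $\theta\le g$ or
$p\ge-g$, provided that the potentials
$\int_{B_R(y)}g(x,t)|x-y|^{-1}dx$ are bounded uniformly in $y$ and $t$, and are
left continuous in $t$. Neustupa and Yang \cite{NY} obtained a local criterion,
also valid in magnetohydrodynamics, which requires
$h\,[\log(1+h)]^{1+\gamma}\in L^\infty_tL^{3/2}_x$ for some $\gamma>0$, with
$h=\theta_+$ or $h=p_-$. Ne\v{c}as and Neustupa \cite{NN} used a Serrin type
condition on $p_-$, but combined it with a condition on the velocity.
The head pressure is also the main tool for excluding self-similar and nearly
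self-similar singularities; see \cite{NRS,PV}.

These works leave open whether the Serrin and Escauriaza-Seregin-\v{S}ver\'ak
theorems have one-sided versions. To our knowledge, no condition
$\theta_+\in L^q_tL^s_x$ or $p_-\in L^q_tL^s_x$ with $q<\infty$ was known to
imply regularity by itself, and neither was
$\theta_+\in L^\infty_tL^{3/2}_x$. The following theorem settles the question
for the head pressure in $\bR^3$.

\begin{theorem}\label{main}
Let $u$ be a regular solution of \eqref{NS} and let $q,s$ satisfy \eqref{line}.
Assume either $n\ge3$ and $n/2<s\le\infty$, or $n=3$ and $s=3/2$. If
$$\theta_+\in L^q(0,T;L^s(\bR^n)),$$
then $u$ is bounded on $\bR^n\times[0,T)$, and hence continues beyond $T$.
\end{theorem}

For the pressure itself we obtain the whole subcritical range.

\begin{theorem}\label{pressure}
Let $n=3$ and let $u$ be a regular solution of \eqref{NS}. If
$$p_-\in L^q(0,T;L^s(\bR^3))\quad\text{for some }q,s\in[1,\infty]
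\text{ with }\frac2q+\frac3s<2,$$
then $u$ is bounded on $\bR^3\times[0,T)$.
\end{theorem}

\begin{remark}
Let $u$ be a Leray-Hopf solution in $\bR^3$ which satisfies the energy
inequality starting from almost every time. Under the hypothesis of either
theorem, $u$ is smooth on $\bR^3\times(0,T]$. Indeed, for almost every $t_0$ it
coincides with the strong solution issuing from $u(t_0)\in H^1$ as long as the
latter exists (see \cite{T}). That solution is regular after $t_0$, and so it
cannot break down at any time in $(t_0,T]$.
\end{remark}

\begin{remark}
If $s<\infty$, then $u\in L^{2q}_tL^{2s}_x$ implies $\theta\in L^q_tL^s_x$.
Thus Theorem \ref{main} contains the classical velocity criteria in this range,
including that of \cite{ESS}. We do not settle the line $2/q+3/s=2$ for $p_-$,
nor the endpoint $s=n/2$ for $\theta_+$ when $n\ge4$.
\end{remark}

Our starting point is the device of \cite{FR0,FR4,S} as used in
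\cite[Lemma 2.10]{LY}. One tests the pressure equation with a radial weight and
groups the terms so that all of them, except the one with $\theta_+$, have the
same sign. Identities of this kind also underlie \cite{SS}. Used at one time,
they bound the critical Morrey norm of $u$ by a potential of $\theta_+$.
Under our hypotheses this potential need not stay bounded as $t\to T$.

The new step is to couple such an identity with the local energy balance. For
$y\in\bR^n$ and $R>0$, let
$$A(y,R,t):=\int_{\bR^n}\frac{R^2|u(x,t)|^2}{(R^2+|x-y|^2)^{n/2}}\,dx,
\qquad M_\beta(t):=\sup_{y,R}R^{-\beta}A(y,R,t).$$
With this weight, an average of $|\theta|$ is bounded by $R\partial_RA$ plus an
average of $\theta_+$. On the other hand, the inviscid flux of kinetic energy is
$\theta u$. At a center and a scale which maximize $A$, we can therefore
estimate the flux in terms of $\theta_+$, with no loss from $\theta_-$. This
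gives the a-priori estimate on which Theorem \ref{main} rests.

\begin{theorem}\label{apriori}
Let $u$ be a regular solution of \eqref{NS} and $0\le t<T$.

{\rm(i)} If $n\ge3$, $n/2<s\le\infty$ and \eqref{line} holds, then
$$M_0(t)\le M_0(0)\exp\Big(C\int_0^t\|\theta_+(\tau)\|_{L^s}^q\,d\tau\Big),$$
where $C$ depends only on $n$ and $s$.

{\rm(ii)} If $n=3$ and $\|\theta_+(\tau)\|_{L^{3/2}}\le K$ on $[0,T)$, then
$M_0(t)\le\max\{M_0(0),CK^4\}$, where $C$ is an absolute constant.
\end{theorem}

For $s>n/2$, the same argument then bounds $M_\beta$ for a small $\beta>0$, and
regularity follows. For $s=3/2$ we use the blow-up and backward uniqueness
scheme of \cite{ESS}. There, the $L^3$ bound makes the blow-up limit decay at
spatial infinity and vanish at the final time. We have no such bound. We obtain
the first property from a linear parabolic inequality for $A$, and the second
from a rigidity lemma for vector fields tangent to spheres.

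Section 2 contains the identities and inequalities for $A$. Theorems
\ref{apriori}, \ref{main} and \ref{pressure} are proved in Sections 3, 4 and 5
respectively.

\section{Preliminary a-priori estimates}

Let $u$ be a regular solution. If it vanishes identically at some time, it does
so at all later times. We may therefore assume $u(\cdot,t)\not\equiv0$ for every
$t$. In this section $C$ depends only on $n$, and integrals without a domain are
taken over $x\in\bR^n$.

Put $z=x-y$ and $\rho=(R^2+|z|^2)^{1/2}$. In addition to
$A=R^2\int|u|^2\rho^{-n}$, we use the following functions of $(y,R,t)$:
\begin{gather*}
D:=R^4\int|\nabla u|^2\rho^{-n},\qquad
E:=R^4\int(|u|^4+p^2)\rho^{-n},\\
F:=R^4\int|\theta||u|\rho^{-n-1},\qquad
I:=R^2\int(u\cdot z)^2\rho^{-n-2},\qquad
W[h]:=R^4\int h\,\rho^{-n-2},
\end{gather*}
and, when $n=3$, $J:=R^2\int|u\times z|^2\rho^{-5}$. We also set
$$a=a(R,t):=\sup_{y'\in\bR^n,\ R'>0}\frac{A(y',R',t)}{\max\{1,R'/R\}}\le M_0(t).$$
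When $h$ scales like $|u|^2$, all these quantities are invariant under
translations and the scaling of \eqref{NS}. In proving an inequality among them
we may thus take $y=0$ and $R=1$. By H\"older's inequality,
\begin{equation}\label{holder}
W[|h|]\le CR^{2-n/s}\|h\|_{L^s},\qquad1\le s\le\infty.
\end{equation}

\begin{lemma}\label{identities}
We have
\begin{align}
R\partial_RA&=2A-nW[|u|^2],\label{id0}\\
R\partial_RA+4nW[\theta_+]&=2n\big(I+W[|\theta|]\big),\label{id1}\\
R\partial_RA&=3J+3W[p]\qquad\text{if }n=3,\label{id2}\\
R^2(\partial_t-\Delta_y)A+2D&\le2nF.\label{energy}
\end{align}
\end{lemma}

\begin{proof}
Differentiating the weight gives \eqref{id0}. The field $X=R^2\rho^{-n}z$ is a
gradient, and
$$\partial_iX_j=R^2\big(\delta_{ij}\rho^{-n}-nz_iz_j\rho^{-n-2}\big)\in L^2,
\qquad\dv X=nR^4\rho^{-n-2}.$$
By the formula for $p$ and Plancherel's theorem,
$\int(u_iu_j\partial_iX_j+p\dv X)=0$. This reads
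\begin{equation}\label{virial}
A=nI-nW[p].
\end{equation}
Inserting \eqref{virial} into \eqref{id0} gives
$R\partial_RA=2nI-2nW[\theta]$. Since $\theta=2\theta_+-|\theta|$, this is
\eqref{id1}. When $n=3$ we have $A=W[|u|^2]+I+J$. Eliminating $I$ from
\eqref{virial} gives $2A-3W[|u|^2]=3J+3W[p]$, which is \eqref{id2}.

For \eqref{energy}, multiply
$$(\partial_t-\Delta)|u|^2+2|\nabla u|^2=-2\dv(\theta u)$$
by $R^4\rho^{-n}$, integrate by parts, and use
$|\nabla\rho^{-n}|\le n\rho^{-n-1}$.
\end{proof}

\begin{lemma}\label{hardy}
There is $c_0\in(0,1]$, depending only on $n$, such that
$$D\ge c_0\Big(\frac32A-R\partial_RA\Big).$$
\end{lemma}

\begin{proof}
Take $y=0$, $R=1$. Using a logarithmic cut-off, fix $\chi\in C_c^\infty(\bR^n)$
with $0\le\chi\le1$, $\chi=1$ on $\{|x|^2\le6n\}$ and
$|x\cdot\nabla\chi|\le1/6$. Then
\begin{align*}
n\rho^{-n-2}&=\dv(\chi\rho^{-n}x)-(x\cdot\nabla\chi)\rho^{-n}
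+n(1-\chi)\rho^{-n-2}\\
&\le\dv(\chi\rho^{-n}x)+\tfrac13\rho^{-n}.
\end{align*}
Multiplying by $|u|^2$ and integrating, we get
$$nW[|u|^2]\le\tfrac13A+C(AD)^{1/2}\le\tfrac12A+CD.$$
Now use \eqref{id0}.
\end{proof}

The velocity part of the next lemma is a weighted form of a known interpolation
inequality for Morrey spaces, cf.\ Adams \cite{Ad}. We prove it by the pointwise
argument of Hedberg \cite{He}.

\begin{lemma}\label{L4}
We have $E\le Ca(D+A)$. Consequently,
\begin{equation}\label{flux}
F^2\le Ca(D+A)\min\big\{W[|\theta|],\,A\big\}.
\end{equation}
\end{lemma}

\begin{proof}
Take $y=0$, $R=1$. Let $m(x)$ be the supremum over $0<r\le1$ of the averages of
$|\nabla u|+|u|$ on $B_r(x)$. For such $r$,
$$|u(x)|\le C\int_{B_r(x)}\frac{|\nabla u(x')|}{|x-x'|^{n-1}}\,dx'
+\frac1{|B_r|}\int_{B_r(x)}|u|.$$
The first term is at most $Crm(x)$. The second is at most $m(x)$, and it is also
at most $Cr^{-1}A(x,r,t)^{1/2}\le Cr^{-1}\sqrt a$. Choose
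$r=(\sqrt a/m(x))^{1/2}$ if $m(x)>\sqrt a$, and $r=1$ otherwise. In both cases
$|u(x)|^2\le C\sqrt a\,m(x)$. The values of $\rho$ at points a bounded distance
apart are comparable. The Hardy-Littlewood theorem, applied on each unit cube,
therefore gives
\begin{equation}\label{u4}
\int|u|^4\rho^{-n}\le Ca\int m^2\rho^{-n}\le Ca(D+A).
\end{equation}

For an integer $k\ge0$ write $p=p_k'+p_k''$, where $p_k'$ is generated by the
restriction of $u_iu_j$ to $B_{2^{k+1}}$. Then
$\|p_k'\|_{L^2}^2\le C\int_{B_{2^{k+1}}}|u|^4$. On $B_{2^k}$,
$$|p_k''|\le C\int_{|x|>2^{k+1}}\frac{|u|^2}{|x|^n}\,dx
\le C\min\big\{A(0,1,t),\,4^{-k}A(0,2^k,t)\big\},$$
so that $|p_k''|^2\le C2^{-k}aA$ there. As $\rho^{-n}$ is comparable to
$\sum_{k\ge0}2^{-kn}\mathbf 1_{B_{2^k}}$, we obtain
$$\int p^2\rho^{-n}\le C\sum_{k\ge0}\Big(2^{-kn}\int_{B_{2^{k+1}}}|u|^4
+2^{-k}aA\Big)\le C\int|u|^4\rho^{-n}+CaA.$$
With \eqref{u4}, this bounds $E$. Finally, the Cauchy-Schwarz inequality gives
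both
$$F^2\le W[|\theta|]\int|\theta||u|^2\rho^{-n}\le CW[|\theta|]E
\quad\text{and}\quad F^2\le A\int\theta^2\rho^{-n-2}\le CAE.$$
These prove \eqref{flux}.
\end{proof}

The three lemmas combine into a differential inequality in which $\theta_-$ does
not appear.

\begin{proposition}\label{key}
There is $C_1$, depending only on $n$, such that
\begin{equation}\label{keyineq}
R^2(\partial_t-\Delta_y)A+c_0(A-R\partial_RA)
\le C_1a\big(R\partial_RA+4nW[\theta_+]\big).
\end{equation}
The expression in parentheses on the right is nonnegative.
\end{proposition}

\begin{proof}
By \eqref{flux} and Young's inequality,
$2nF\le\frac{c_0}2(D+A)+CaW[|\theta|]$. Hence \eqref{energy} and Lemma
\ref{hardy} give
\begin{align*}
R^2(\partial_t-\Delta_y)A&\le-D+\tfrac{c_0}2A+CaW[|\theta|]\\
&\le-c_0(A-R\partial_RA)+CaW[|\theta|].
\end{align*}
Both assertions now follow from \eqref{id1}, because $I\ge0$.
\end{proof}

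We differentiate the supremum $M_\beta$ in the usual way; cf.\ Hamilton
\cite{Ha}.

\begin{lemma}\label{max}
Let $|\beta|\le1/2$. Then $M_\beta$ is locally Lipschitz on $[0,T)$, and the
supremum defining it is attained. Suppose that $M_\beta$ is differentiable at
$t\in(0,T)$, and let $(y,R)$ be a maximum point. Then, at $(y,R,t)$,
\begin{equation}\label{atmax}
R\partial_RA=\beta A,\qquad D\ge c_0A,\qquad
\frac{M_\beta'}{M_\beta}\le\frac{(\partial_t-\Delta_y)A}{A}.
\end{equation}
If $\beta\ge0$, we also have $a=A$ there.
\end{lemma}

\begin{proof}
We have $A\le R^{2-n}\|u\|_{L^2}^2$ and $A\le CR\|u\|_{L^{2n}}^2$, and there are
similar bounds for $\partial_tA$. So on compact time intervals $A+|\partial_tA|$
is bounded by a multiple of $\min\{R,1/R\}$. Moreover, $A\to0$ as
$|y|\to\infty$, locally uniformly in $R$. This proves the first two claims.

At a maximum point, $R\partial_RA=\beta A$ and $\Delta_yA\le0$, and Lemma
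\ref{hardy} gives $D\ge c_0A$. The function
$\tau\mapsto M_\beta(\tau)-R^{-\beta}A(y,R,\tau)$ has a minimum at $t$, so
$M_\beta'/M_\beta=\partial_tA/A$. This proves \eqref{atmax}. The last claim
follows from $A(y',R',t)\le(R'/R)^\beta A(y,R,t)$.
\end{proof}

The following consequence of a subcritical Morrey bound is standard.

\begin{lemma}\label{subcritical}
If $M_\beta$ is bounded on $[0,T)$ for some $\beta\in(0,1/2]$, then $u$ is
bounded on $\bR^n\times[0,T)$.
\end{lemma}

\begin{proof}
Let $M=\sup M_\beta$. Fix $T'<T$ and let $N$ be the supremum of $|u|$ on
$\bR^n\times[0,T']$. Duhamel's formula reads
$$u(t)=e^{t\Delta}u(0)-\int_0^t\Gamma(\cdot,\tau)*(u\otimes u)(t-\tau)\,d\tau,$$
where the gradient $\Gamma$ of the Oseen kernel satisfies
$|\Gamma(x,\tau)|\le C(|x|^2+\tau)^{-(n+1)/2}$. At a point $y$, the integrand is
bounded both by $CN^2\tau^{-1/2}$ and by $C\tau^{-3/2}A(y,\sqrt\tau,t-\tau)$.
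Therefore
\begin{align*}
N&\le\|u(0)\|_{L^\infty}
+C\int_0^\infty\min\big\{N^2\tau^{-1/2},\,M\tau^{(\beta-3)/2}\big\}\,d\tau\\
&\le\|u(0)\|_{L^\infty}+CM^{\frac1{2-\beta}}N^{\frac{2-2\beta}{2-\beta}}.
\end{align*}
The last exponent is less than $1$, so $N$ is bounded independently of $T'$.
\end{proof}

\section{Proof of Theorem \ref{apriori}}

For $s>n/2$ we write $\sigma:=2-n/s\in(0,2]$, so that \eqref{line} means
$q=2/\sigma$. We will use the elementary inequality
\begin{equation}\label{young}
R^{-2}(R^\sigma g-c)\le C(c,\sigma)\,g^{2/\sigma}
\qquad\text{for }R>0,\ c>0,\ g\ge0.
\end{equation}

\begin{lemma}\label{gronwall}
Let $n/2<s\le\infty$, $q=2/\sigma$ and $0\le\beta\le1/2$. If
$C_1\beta M_0\le c_0/4$ on $[0,T)$, then
$$M_\beta(t)\le M_\beta(0)\exp\Big(C\int_0^t\|\theta_+(\tau)\|_{L^s}^q\,d\tau\Big),$$
where $C$ depends only on $n$ and $s$.
\end{lemma}

\begin{proof}
Evaluate \eqref{keyineq} at a maximum point given by Lemma \ref{max}, where
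$a=A\le M_0$, and divide by $A$. By \eqref{atmax} and \eqref{holder}, for almost
every $t$,
$$R^2\frac{M_\beta'}{M_\beta}\le-c_0(1-\beta)+C_1\beta A+4nC_1W[\theta_+]
\le-\frac{c_0}4+CR^\sigma\|\theta_+\|_{L^s}.$$
By \eqref{young}, $M_\beta'\le C\|\theta_+\|_{L^s}^qM_\beta$. Integration in time
gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
Part (i) is Lemma \ref{gronwall} with $\beta=0$.

For (ii), let $M_0$ be differentiable at $t$. It is enough to show that
$M_0'(t)\le0$ whenever $M_0(t)\ge CK^4$. After a translation and a rescaling,
neither of which changes $K$, the maximum point is $(y,R)=(0,1)$. Below,
$\rho=(1+|x|^2)^{1/2}$.

We first use the maximality with respect to all larger scales. It gives
$$\int_1^\infty\frac{\partial_RA(0,R,t)}{R}\,dR
=\int_1^\infty\frac{A(0,R,t)-A(0,1,t)}{R^2}\,dR\le0.$$
Multiply \eqref{id1} at $(0,R,t)$ by $R^{-2}$ and integrate over $R>1$. We have
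$W[\theta_+]\le CK$ by \eqref{holder}, and
$\int_1^\infty R^2(R^2+|x|^2)^{-5/2}dR\ge\rho^{-2}/C$. It follows that
\begin{equation}\label{thetaL1}
\int|\theta|\rho^{-2}\le CK.
\end{equation}

At $(0,1,t)$ we have $a=A\le D/c_0$, so $E\le CD^2$ by Lemma \ref{L4}. The
Sobolev inequality gives $\|\rho^{-3/2}u\|_{L^6}^2\le C(D+A)\le CD$. Since
$\rho^{-4}\le\rho^{-10/3}$, H\"older's inequality and \eqref{thetaL1} yield
$$F\le\Big(\int|\theta|\rho^{-2}\Big)^{\frac23}
\Big(\int\theta^2\rho^{-3}\Big)^{\frac16}
\Big(\int|u|^6\rho^{-9}\Big)^{\frac16}\le CK^{2/3}D^{5/6}.$$
By \eqref{energy} and \eqref{atmax},
$$M_0'\le-2D+CK^{2/3}D^{5/6}.$$
As $D\ge c_0M_0$, the right side is nonpositive once $M_0\ge CK^4$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main} for $s>n/2$]
By Theorem \ref{apriori}(i), $M_0$ is bounded on $[0,T)$. So Lemma
\ref{gronwall} applies with some $\beta\in(0,1/2]$, and $M_\beta$ is bounded.
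Lemma \ref{subcritical} completes the proof.
\end{proof}

In the rest of this section $n=3$ and $\|\theta_+(t)\|_{L^{3/2}}\le K$ on
$[0,T)$. By Theorem \ref{apriori}(ii), there is $\Lambda$ such that
\begin{equation}\label{typeI}
A(y,R,t)\le\Lambda\qquad\text{for all }y,R,t.
\end{equation}
Constants $C$ may now depend on $K$ and $\Lambda$. We write
$Q_r(y,t)=B_r(y)\times(t-r^2,t)$ and $Q_r=Q_r(0,0)$.

We need two known results. Suitable weak solutions are understood in the sense
of \cite{CKN,ESS}, and a point is singular if the solution is not bounded in any
neighborhood of it.

\begin{known}[\cite{CKN,NRS,Ser}; see also {\cite[Lemma 2.2]{ESS}}]\label{ckn}
There are absolute constants $\varepsilon_0>0$ and $\kappa_j$, $j\ge0$, with the
following property. If $(v,\pi)$ is a suitable weak solution in $Q_r(y,t)$ and
$$r^{-2}\int_{Q_r(y,t)}\big(|v|^3+|\pi|^{3/2}\big)\le\varepsilon_0,$$
then $|\nabla^jv|\le\kappa_jr^{-j-1}$ in $Q_{r/2}(y,t)$ for all $j$.
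Moreover, the singular set of any suitable weak solution has zero
one-dimensional parabolic Hausdorff measure, and all spatial derivatives of $v$
are locally bounded outside this set.
\end{known}

\begin{known}[{\cite[Theorems 4.1 and 5.1]{ESS}}]\label{bu}
Let $\omega$ be a continuous vector field on $\Omega\times(t_1,t_2]$. Assume that
$\omega$, $\nabla\omega$, $\nabla^2\omega$, $\partial_t\omega$ are bounded and
that $|\partial_t\omega-\Delta\omega|\le C(|\omega|+|\nabla\omega|)$ for some
constant $C$.

{\rm(i)} If $\Omega$ is a half-space and $\omega(\cdot,t_2)=0$, then
$\omega\equiv0$.

{\rm(ii)} If $\Omega$ is a ball centered at $x_0$ and $\omega$ vanishes near
$(x_0,t_2)$, then $\omega(\cdot,t_2)=0$ in $\Omega$.
\end{known}

It is known that a bound such as \eqref{typeI} controls the other scaled
energies; cf.\ Seregin \cite{Se}. Here this follows quickly from Section 2.

\begin{lemma}\label{local}
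If $r^2\le t_0<T$, then
$\displaystyle\int_{Q_r(y,t_0)}\big(|\nabla u|^2+|u|^4+p^2\big)\le Cr$.
\end{lemma}

\begin{proof}
Take $R=r$. We have $R^2|\Delta_yA|\le CA\le C$, and $F\le C(D+1)^{1/2}$ by
\eqref{flux}. So \eqref{energy} gives $R^2\partial_tA+D\le C$. Integrate over
$(t_0-r^2,t_0)$, and use \eqref{typeI} and $E\le C(D+1)$.
\end{proof}

Next we show that, at each small scale, the solution is small outside a bounded
number of balls. Define
$$S(y,r,t_0):=r^{-3}\int_{Q_r(y,t_0)}\big(|u|^2+|p|\big).$$

\begin{lemma}\label{sparse}
For every $\varepsilon>0$ there are $r_\varepsilon>0$ and an integer
$N_\varepsilon$ with the following property. If $0<r\le r_\varepsilon$ and
$T/2\le t_0<T$, then $\{y:S(y,r,t_0)>\varepsilon\}$ is covered by
$N_\varepsilon$ balls of radius $2r$.
\end{lemma}

\begin{proof}
By the last assertion of Proposition \ref{key}, we may replace $a$ by $\Lambda$
in \eqref{keyineq}. With $b=c_0+C_1\Lambda$, this gives the linear inequality
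\begin{equation}\label{linear}
(\partial_t-\Delta_y)A-\frac bR\,\partial_RA+\frac{c_0}{R^2}A
\le\frac C{R^2}W[\theta_+].
\end{equation}
Let $\gamma=c_0/b$. Given $\delta>0$, choose $L>0$ with
$\Lambda(1+2bL)^{-\gamma/2}\le\delta$. Let $Lr^2\le t_1<T$. For
$t_1-Lr^2\le t\le t_1$, put
$$R(t)=\big(r^2+2b(t_1-t)\big)^{1/2},\qquad
Z(y,t)=\Big(\frac r{R(t)}\Big)^\gamma A(y,R(t),t).$$
Since $R'=-b/R$ and $R\ge r$, \eqref{linear} implies
$$(\partial_t-\Delta_y)Z\le f:=CR(t)^{-2}W[\theta_+](y,R(t),t).$$
The function $f(\cdot,t)$ is the convolution of $\theta_+(\cdot,t)$ with a kernel
whose $L^1$ norm is independent of $R$. Hence $\|f(\cdot,t)\|_{L^{3/2}}\le C$.
Also, $Z$ is bounded and $Z\le\delta$ at $t=t_1-Lr^2$. The maximum principle for
the heat equation gives
$$A(\cdot,r,t_1)\le\delta+\int_{t_1-Lr^2}^{t_1}e^{(t_1-t)\Delta}f(\cdot,t)\,dt,$$
and therefore
\begin{equation}\label{Aplus}
\big\|(A(\cdot,r,t_1)-\delta)_+\big\|_{L^{3/2}}\le CLr^2.
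\end{equation}

By \eqref{id0} and \eqref{id1}, $W[|\theta|]\le A+2W[\theta_+]$. So, with $R=r$,
$$r^{-1}\int_{B_r(y)}\big(|u|^2+|p|\big)\le C_2\big(A+W[\theta_+]\big)$$
for an absolute constant $C_2$. As above, the $L^{3/2}$ norm of $W[\theta_+]$ in
$y$ is at most $Cr^2$. We average over $t_1\in(t_0-r^2,t_0)$ and use
\eqref{Aplus}. For $(L+1)r^2\le T/2$, this gives
$$\big\|(S(\cdot,r,t_0)-C_2\delta)_+\big\|_{L^{3/2}}\le C(L+1)r^2.$$
Take $C_2\delta=\varepsilon/16$ and replace $r$ by $2r$. By Chebyshev's
inequality, for all small $r$,
\begin{equation}\label{measure}
\big|\{y:S(y,2r,t_0)>\varepsilon/8\}\big|\le C_\varepsilon r^3.
\end{equation}
If $S(y,r,t_0)>\varepsilon$, then $B_r(y)$ lies in the set in \eqref{measure}.
This bounds the number of such points $y$ with mutual distances at least $2r$.
A maximal family of them provides the centers of the required balls.
\end{proof}

The following rigidity lemma will identify the blow-up limit at the final time.

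\begin{lemma}\label{rigid}
Let $w$ be a smooth vector field on $\{x\in\bR^3:|x|>L\}$ such that
$$\dv w=0,\qquad x\cdot w=0,\qquad
\Delta\frac{|w|^2}2=\dv\big((w\cdot\nabla)w\big).$$
Then $w\equiv0$.
\end{lemma}

\begin{proof}
Write $x=r\zeta$ with $\zeta\in S^2$, and set $\xi(r,\zeta)=rw(r\zeta)$ and
$e=|\xi|^2/2$. For each $r$, $\xi$ is a divergence-free tangent field on the
unit sphere. Let $Y=\nabla_\xi\xi$ be its covariant derivative along itself.
Then $(w\cdot\nabla)w=r^{-3}(Y-2e\zeta)$ and $|w|^2/2=r^{-2}e$. In polar
coordinates,
\begin{align*}
r^4\dv\big((w\cdot\nabla)w\big)&=\dv_SY-2re_r+2e,\\
r^4\Delta(r^{-2}e)&=r^2e_{rr}+\Delta_Se-2re_r+2e,
\end{align*}
where the subscript $S$ refers to the unit sphere. The last hypothesis thus
becomes
\begin{equation}\label{polar}
r^2e_{rr}+\Delta_Se=\dv_SY.
\end{equation}

We claim that
\begin{equation}\label{gauss}
e\dv_SY-Y\cdot\nabla_Se=2e^2.
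\end{equation}
This is clear where $\xi=0$. Elsewhere let $\eta=\xi/|\xi|$ and
$V=\nabla_\eta\eta-(\dv_S\eta)\eta$. The Ricci identity gives the classical
formula
$$\dv_SV=\operatorname{tr}\big((\nabla\eta)^2\big)
-(\operatorname{tr}\nabla\eta)^2+\operatorname{Ric}(\eta,\eta)=1.$$
Here the first two terms cancel, because $\nabla\eta$ takes values in the line
orthogonal to $\eta$ and so has rank at most one. Since $\dv_S\xi=0$, we have
$Y=\nabla_\xi\xi-(\dv_S\xi)\xi=2eV$, and \eqref{gauss} follows.

Let $G(e)=e/(1+e)$. By \eqref{gauss},
$$\dv_S\frac Y{1+e}=\frac{\dv_SY+2e^2}{(1+e)^2}=G'(e)\dv_SY+2G(e)^2.$$
Set $\Phi(r)=\int_{S^2}G(e)$, so that $0\le\Phi\le4\pi$. Using \eqref{polar},
the last identity and $G''<0$, we find
$$r^2\Phi''=\int_{S^2}G''(e)\big(r^2e_r^2+|\nabla_Se|^2\big)
-2\int_{S^2}G(e)^2\le-\frac{\Phi^2}{2\pi}.$$
Thus $\Phi$ is concave and nonnegative on $(L,\infty)$, and hence $\Phi'\ge0$.
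For $r\ge r_0>L$ it follows that
$$\Phi'(r)\ge-\int_r^\infty\Phi''\ge\frac{\Phi(r_0)^2}{2\pi r}.$$
As $\Phi$ is bounded, $\Phi(r_0)=0$. Since $r_0$ is arbitrary, $w\equiv0$.
\end{proof}

\begin{remark}
The lemma fails in $\bR^4$, where $w=|x|^{-2}(-x_2,x_1,-x_4,x_3)$ satisfies all
three equations.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main} for $n=3$, $s=3/2$]
Suppose that $u$ is unbounded. Then there are points $(x_k,t_k)$ with $t_k\to T$
and $H_k:=|u(x_k,t_k)|\to\infty$.

\medskip\noindent\emph{Step 1: choice of the scales.}
Let $r_1=H_k^{-1/2}$, $r_2=H_k^{-1/4}$ and $\ell_k=\log(r_2/r_1)\to\infty$. We
have
$$\int_{r_1}^{r_2}R^4\rho^{-5}\,\frac{dR}R
\le C\min\big\{r_1^{-1},\,|z|^{-1},\,r_2^4|z|^{-5}\big\},$$
and the right side has $L^3$ norm at most $C(1+\ell_k)^{1/3}$. Integrating
\eqref{id1} at $(x_k,R,t_k)$ and using \eqref{typeI}, we obtain
$$\int_{r_1}^{r_2}\big(I+W[|\theta|]\big)\frac{dR}R
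\le\Lambda+CK(1+\ell_k)^{1/3}=o(\ell_k).$$
So there are $\lambda_k\in[r_1,r_2]$ such that $I+W[|\theta|]$, evaluated at
$(x_k,\lambda_k,t_k)$, tends to $0$. Define
$$u_k(x,t)=\lambda_ku(x_k+\lambda_kx,\,t_k+\lambda_k^2t),$$
and let $p_k$ and $\theta_k$ be the pressure and head pressure of $u_k$. Then
$\lambda_k\to0$, and
\begin{gather}
|u_k(0,0)|\ge H_k^{1/2}\to\infty,\label{large}\\
\int\frac{(x\cdot u_k(x,0))^2+|\theta_k(x,0)|}{(1+|x|^2)^{5/2}}\,dx\to0.
\label{defect}
\end{gather}

The bounds in \eqref{typeI} and Lemma \ref{local} are scale invariant. By the
Aubin-Lions lemma we may pass to a subsequence such that, for every $r$,
$u_k\to v$ in $L^3(Q_r)$ and $p_k\rightharpoonup\pi$ in $L^2(Q_r)$. The limit
$(v,\pi)$ is a suitable weak solution, and
\begin{equation}\label{growth}
\int_{B_r}|v(x,t)|^2\,dx\le Cr\qquad\text{for all }r>0\text{ and a.e. }t<0.
\end{equation}

\medskip\noindent\emph{Step 2: bounds outside a ball.}
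By the Cauchy-Schwarz inequality and Lemma \ref{local},
$$r^{-2}\int_{Q_r(y,t_0)}\big(|u|^3+|p|^{3/2}\big)\le CS(y,r,t_0)^{1/2}.$$
Choose $\varepsilon$ with $C\varepsilon^{1/2}\le\varepsilon_0$. Apply Lemma
\ref{sparse} and Theorem \ref{ckn} with $r=2\lambda_k$ and $t_0=t_k$. For large
$k$, there are $N_\varepsilon$ balls of radius $4$ such that, for $x$ outside
them,
\begin{equation}\label{smooth}
|\nabla^ju_k(x,t)|\le\kappa_j,\qquad-1<t\le0,\quad j\ge0.
\end{equation}
Along a subsequence, each of the $N_\varepsilon$ centers either converges or
tends to infinity. So there is $L>0$ such that \eqref{smooth} holds on any given
compact subset of $\Omega_L:=\{|x|>L\}$ once $k$ is large.

Passing to a further subsequence, $u_k(\cdot,0)\to w$ in
$C^\infty_{loc}(\Omega_L)$. By \eqref{smooth} and the vorticity equation, the
time derivatives of $\curl u_k$ are bounded as well. Hence $\curl u_k$ converges
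to $\omega:=\curl v$ locally uniformly on $\Omega_L\times(-1,0]$, and
$\omega(\cdot,0)=\curl w$. On this set, $v$, each of its spatial derivatives, and
$\partial_t\omega$ are bounded, and
\begin{equation}\label{vorticity}
\partial_t\omega-\Delta\omega=(\omega\cdot\nabla)v-(v\cdot\nabla)\omega.
\end{equation}

\medskip\noindent\emph{Step 3: the limit vanishes.}
By \eqref{defect}, $x\cdot w=0$ and $\theta_k(\cdot,0)\to0$ in $L^1_{loc}$. The
pressure equation can be written as
$$\Delta\theta_k=\Delta\frac{|u_k|^2}2-\dv\big((u_k\cdot\nabla)u_k\big).$$
Letting $k\to\infty$ at $t=0$, we see that $w$ satisfies the hypotheses of Lemma
\ref{rigid}. Thus $w=0$, and $\omega(\cdot,0)=0$ in $\Omega_L$. By
\eqref{vorticity} and Theorem \ref{bu}(i), $\omega=0$ in
$\{x_3>L\}\times(-1,0)$.

By Theorem \ref{ckn}, for almost every $t\in(-1,0)$ no singular point of $v$
lies on $\bR^3\times\{t\}$. Fix such a $t$, and let $B$ be any ball centered in
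$\{x_3>L\}$. By compactness, $v$ and its spatial derivatives are bounded on
$B\times(t-\delta,t]$ for some $\delta>0$, and \eqref{vorticity} holds there.
Theorem \ref{bu}(ii) gives $\omega(\cdot,t)=0$ in $B$, and hence in $\bR^3$. So
$v(\cdot,t)$ is harmonic. By \eqref{growth}, $v=0$ in $\bR^3\times(-1,0)$.

\medskip\noindent\emph{Step 4: the contradiction.}
We now know that $u_k\to0$ in $L^3(B_r\times(-1,0))$ for every $r\ge2$. Split
$p_k$ into the parts generated by $u_k\otimes u_k$ inside and outside $B_r$. The
first part tends to $0$ in $L^{3/2}(Q_1)$ by the Calder\'on-Zygmund theorem. By
\eqref{typeI}, the second is bounded on $Q_1$ by
$$C\int_{|x|>r}|u_k|^2|x|^{-3}\,dx\le Cr^{-2}.$$
Since $r$ is arbitrary, $\int_{Q_1}(|u_k|^3+|p_k|^{3/2})\to0$. Theorem \ref{ckn}
gives $|u_k(0,0)|\le\kappa_0$ for large $k$. This contradicts \eqref{large}.
\end{proof}

\section{Proof of Theorem \ref{pressure}}

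In this section $n=3$, and \eqref{id2} takes the place of \eqref{id1}. It
controls only the part of $u$ tangent to the spheres about $y$. The next lemma
shows that a divergence-free field for which this part is relatively small must
have a large gradient.

\begin{lemma}\label{radial}
We have $W[|u|^2]\le C\big(J+(JD)^{1/2}\big)$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Take $y=0$, $R=1$. Since $\dv u=0$, we have
$\int u\cdot\nabla\big(\rho^{-4}\,x\cdot u\big)=0$. Insert the identities
\begin{gather*}
u\cdot\nabla(x\cdot u)=|u|^2+\tfrac12\,x\cdot\nabla|u|^2+(u\times x)\cdot\curl u,\\
(x\cdot u)^2=|x|^2|u|^2-|u\times x|^2,
\end{gather*}
and integrate the term with $x\cdot\nabla|u|^2$ by parts. The result is
$$\frac12\int\big(\rho^{-4}+4|x|^2\rho^{-6}\big)|u|^2
=4\int\rho^{-6}|u\times x|^2+\int\rho^{-4}(u\times x)\cdot\curl u.$$
The left side is at least $\frac12W[|u|^2]$. The right side is at most
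$4J+(2JD)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pressure}]
Let $\sigma=2-3/s\in(0,2]$, $q_0=2/\sigma$ and $g(t)=\|p_-(t)\|_{L^s}$. By
hypothesis $q>q_0$, and we may assume that $q$ is finite. Below, $C$ depends
only on $s$. By \eqref{id2} and \eqref{holder},
\begin{equation}\label{mono}
R\partial_RA\ge3J-CR^\sigma g.
\end{equation}
Integration in $R$ gives
\begin{equation}\label{mono2}
A(y,R',t)\le A(y,R,t)+CR^\sigma g(t)\qqu\text{for }R'<R.
\end{equation}
At a maximum point as in Lemma \ref{max}, we have $A\le D/c_0$. There,
\eqref{energy} and \eqref{flux} yield
\begin{equation}\label{crude}
R^2A\,\frac{M_\beta'}{M_\beta}\le-2D+C(aAD)^{1/2}\le-D+CaA.
\end{equation}

\medskip\noindent\emph{Step 1: a slightly supercritical bound.}
Let $\varepsilon=\min\{1/2,\sigma(q-q_0)\}$ and $\beta=-\varepsilon$. At a
maximum point, $R\partial_RA=-\varepsilon A$, so \eqref{mono} forces
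$\varepsilon A\le CR^\sigma g$. For $R'\ge R$ we have $A(y',R',t)\le A$ by
maximality. For $R'<R$ we have $A(y',R',t)\le A+CR^\sigma g$ by \eqref{mono2}.
Hence $a\le C\varepsilon^{-1}R^\sigma g$. By \eqref{crude} and \eqref{young},
$$\frac{M_{-\varepsilon}'}{M_{-\varepsilon}}
\le R^{-2}\big(C\varepsilon^{-1}R^\sigma g-c_0\big)\le C_\varepsilon g^{q_0}
\qquad\text{for a.e. }t.$$
So $M_{-\varepsilon}$ is bounded on $[0,T)$, say by $M$. We use
$A\le MR^{-\varepsilon}$ for $R\ge(1+g(t))^{-1/\sigma}$, and \eqref{mono2} for
smaller scales. This gives
$$M_0(t)\le M(1+g(t))^{\varepsilon/\sigma}+C.$$
By the choice of $\varepsilon$,
\begin{equation}\label{integrable}
\int_0^TM_0\,g^{q_0}\,dt<\infty.
\end{equation}

\medskip\noindent\emph{Step 2: critical and subcritical bounds.}
Let $0\le\beta\le1/2$, and consider a time at which $M_\beta'>0$. At a maximum
point $a=A$, so \eqref{crude} gives $D\le CA^2$. On the other hand, \eqref{id0}
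gives $W[|u|^2]=(2-\beta)A/3\ge A/2$. Since $J\le A\le D/c_0$, Lemma \ref{radial}
implies $A^2\le CJD$. As $D>0$, we conclude that $J\ge c_1$ for an absolute
constant $c_1>0$.

Assume now that $\beta M_0\le c_1$ on $[0,T)$. Then \eqref{mono} gives
$CR^\sigma g\ge3J-\beta A\ge2c_1$, that is, $R^{-2}\le Cg^{q_0}$. Returning to
\eqref{crude}, we obtain
$$M_\beta'\le CM_0\,g^{q_0}M_\beta.$$
This is trivially true when $M_\beta'\le0$, so it holds for almost every $t$. By
\eqref{integrable}, $M_\beta$ is bounded on $[0,T)$.

The assumption $\beta M_0\le c_1$ holds for $\beta=0$, so $M_0$ is bounded. It
then holds for some $\beta\in(0,1/2]$, and Lemma \ref{subcritical} shows that
$u$ is bounded.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} D. R. Adams, \emph{A note on Riesz potentials},
Duke Math. J. 42 (1975), 765--778.

\bibitem{BG} L. C. Berselli and G. P. Galdi, \emph{Regularity criteria involving
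the pressure for the weak solutions to the Navier-Stokes equations},
Proc. Amer. Math. Soc. 130 (2002), 3585--3595.

\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, \emph{Partial regularity
of suitable weak solutions of the Navier-Stokes equations},
Comm. Pure Appl. Math. 35 (1982), 771--831.

\bibitem{CL} D. Chae and J. Lee, \emph{Regularity criterion in terms of pressure
for the Navier-Stokes equations}, Nonlinear Anal. 46 (2001), 727--735.

\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v{S}ver\'ak,
\emph{$L_{3,\infty}$-solutions of the Navier-Stokes equations and backward
uniqueness}, Russian Math. Surveys 58 (2003), 211--250.

\bibitem{FR0} J. Frehse and M. R\r{u}\v{z}i\v{c}ka, \emph{On the regularity of
the stationary Navier-Stokes equations},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 21 (1994), 63--95.

\bibitem{FR1} J. Frehse and M. R\r{u}\v{z}i\v{c}ka, \emph{Regularity for the
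stationary Navier-Stokes equations in bounded domains},
Arch. Rational Mech. Anal. 128 (1994), 361--380.

\bibitem{FR4} J. Frehse and M. R\r{u}\v{z}i\v{c}ka, \emph{Existence of regular
solutions to the stationary Navier-Stokes equations},
Math. Ann. 302 (1995), 699--717.

\bibitem{GLWX} C. Gui, H. Liu, Y. Wang and C. Xie, \emph{Rigidity of stationary
Navier-Stokes solutions with transverse bound in dimensions five and higher},
arXiv:2609.26323.

\bibitem{Ha} R. S. Hamilton, \emph{Four-manifolds with positive curvature
operator}, J. Differential Geom. 24 (1986), 153--179.

\bibitem{He} L. I. Hedberg, \emph{On certain convolution inequalities},
Proc. Amer. Math. Soc. 36 (1972), 505--510.

\bibitem{LY} Y. Y. Li and Z. Yang, \emph{Regular solutions of the stationary
Navier-Stokes equations on high dimensional Euclidean space},
Comm. Math. Phys. 394 (2022), 711--734; arXiv:2101.03640.

\bibitem{NN} J. Ne\v{c}as and J. Neustupa, \emph{New conditions for local
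regularity of a suitable weak solution to the Navier-Stokes equation},
J. Math. Fluid Mech. 4 (2002), 237--256.

\bibitem{NRS} J. Ne\v{c}as, M. R\r{u}\v{z}i\v{c}ka and V. \v{S}ver\'ak,
\emph{On Leray's self-similar solutions of the Navier-Stokes equations},
Acta Math. 176 (1996), 283--294.

\bibitem{NY} J. Neustupa and M. Yang, \emph{New regularity criteria for weak
solutions to the MHD equations in terms of an associated pressure},
J. Math. Fluid Mech. 23 (2021).

\bibitem{PV} B. Pineau and V. Vicol, \emph{On rotated backwards self-similar
solutions of the incompressible 3D Navier-Stokes equations}, arXiv:2607.09619.

\bibitem{Se} G. Seregin, \emph{Estimates of suitable weak solutions to the
Navier-Stokes equations in critical Morrey spaces},
J. Math. Sci. 143 (2007), 2961--2968.

\bibitem{SS} G. Seregin and V. \v{S}ver\'ak, \emph{Navier-Stokes equations with
lower bounds on the pressure}, Arch. Ration. Mech. Anal. 163 (2002), 65--86.

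\bibitem{Ser} J. Serrin, \emph{On the interior regularity of weak solutions of
the Navier-Stokes equations}, Arch. Rational Mech. Anal. 9 (1962), 187--195.

\bibitem{S} M. Struwe, \emph{Regular solutions of the stationary Navier-Stokes
equations on $\bR^5$}, Math. Ann. 302 (1995), 719--741.

\bibitem{T} T.-P. Tsai, \emph{Lectures on Navier-Stokes equations},
Graduate Studies in Mathematics 192, Amer. Math. Soc., 2018.

\bibitem{WY} W. Wang and G. Yang, \emph{Regular solutions of the stationary
Navier-Stokes equations in arbitrarily high dimensions}, arXiv:2609.24206.

\end{thebibliography}
\end{document}
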